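\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathbb H}
\newcommand\n{\mathbf n}
\newcommand\m{\mathbf m}
\newcommand\PP{\mathbf P}
\newcommand\EE{\mathbf E}
\newcommand\CC{\mathbf C}
\newcommand\one{\mathbf 1}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}

\title{Marginal triviality of Ising and $\varphi^4$ models\\ without reflection positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a ferromagnetic Ising model on $\Z^4$ whose interaction has finite range, has the symmetries of the lattice, and includes the nearest-neighbour bonds. We prove that all its critical and near-critical scaling limits are Gaussian. The same holds for Ising and $\varphi^4$ models whose interaction has arbitrary range and decreases with distance, both in dimension four and, when $J_x\geq c|x|^{-3d/2}$, in dimensions $d\leq 3$. For the Ising model on $\Z^4$, the renormalised coupling constant vanishes at criticality as soon as the interaction is summable, includes the nearest-neighbour bonds, and is even in each coordinate. The earlier triviality theorems in these marginal cases, due to Aizenman and Duminil-Copin and to Panis, require reflection positivity. We replace it by two arguments. An infrared bound is derived from the FKG inequality by conditioning on a mirror plane. The tree diagram bound is then improved by a weighted second moment method, which needs no symmetry, no regular scales and no mixing property.
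\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper concerns ferromagnetic spin systems on $\Z^d$ with formal law
\begin{equation}\label{eq:model}
\frac1Z\exp\Big(\beta\sum_{\{x,y\}}J_{x-y}\tau_x\tau_y\Big)\prod_x\mathrm d\rho(\tau_x).
\end{equation}
The measure $\rho$ is either uniform on $\{-1,1\}$ (the Ising model), or proportional to $e^{-g_0\tau^4-a_0\tau^2}\mathrm d\tau$ with $g_0>0$ and $a_0\in\mathbb R$ (the $\varphi^4$ model). A scaling limit is called \emph{trivial} when it is Gaussian. Renormalisation group theory predicts that critical scaling limits are trivial when $d\geq4$, whatever the details of $J$. Slowly decaying interactions should bring this behaviour down to lower dimensions, the marginal decay being $J_x\asymp|x|^{-3d/2}$.

For the nearest-neighbour interaction, triviality was proved by Aizenman \cite{A82} and Fr\"ohlich \cite{F82} when $d\geq5$, and by Aizenman and Duminil-Copin \cite{ADC} when $d=4$. Panis \cite{P} extended these theorems to long-range interactions, including the marginal ones in dimensions $d\le3$.

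All these results rest on \emph{reflection positivity} \cite{FSS,FILS}. This algebraic property plays no role in the prediction, and it is easily destroyed. A reflection positive interaction of finite range vanishes outside the unit cube (see \cite{FILS} and \cite[Section~3.1]{P}), so adding a coupling between $0$ and $2\mathbf e_1$ to the nearest-neighbour model already puts it out of reach. The other available methods need a small parameter. The lace expansion \cite{Sak} and the random walk method of \cite{DMPS} treat sufficiently spread-out models when $d>4$, and the rigorous renormalisation group treats weakly coupled $\varphi^4$ models when $d=4$ \cite{GK,BBS}. We know of no earlier proof of triviality for a four-dimensional Ising model that is not reflection positive.

Our aim is to remove this hypothesis in the marginal cases. In \cite{ADC,P} it is used in two ways. It gives the infrared bound, and it gives a spectral representation of the two-point function. The latter produces regular scales, then a mixing property for random currents, and finally an improvement of Aizenman's tree diagram bound.

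For the first use, we condition on the spins of a mirror plane. The conditional measure is no longer a product over the two sides, but it is still symmetric and still satisfies the FKG inequality. This suffices to show that layer magnetisations vary at most diffusively from layer to layer.

For the second use, we count the intersections of two current clusters with weights that give equal importance to many well separated annuli. The weighted count is concentrated, although the plain count is not expected to be. This idea is familiar from the study of random walk intersections, see e.g.\ \cite{Law}. Here it shows that the tree diagram bound can be improved whenever the critical two-point function tends to zero without being square summable.

\subsection{Definitions and statement of the results}

Throughout, the interaction satisfies
\begin{itemize}
\item[\textbf{(A)}] $J_0=0$, $\;J_x=J_{-x}\geq0$, $\;\sum_xJ_x<\infty$, and $J_{\mathbf e_i}>0$ for $1\leq i\leq d$.
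\end{itemize}
Let $\langle\cdot\rangle_{\Lambda,\beta}$ be the measure \eqref{eq:model} in a finite set $\Lambda$ with free boundary conditions, and let $\langle\cdot\rangle_\beta$ be its limit as $\Lambda\nearrow\Z^d$. With $\Lambda_R=[-R,R]^d\cap\Z^d$, put
\[
G_\beta(x)=\langle\tau_0\tau_x\rangle_\beta,\qquad\chi_R(\beta)=\sum_{x\in\Lambda_R}G_\beta(x),\qquad\chi(\beta)=\sum_{x\in\Z^d}G_\beta(x).
\]
The critical point is $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$. Each of the next two conditions corresponds to an effective dimension at least four, in the language of \cite{P}. Under either one, $\beta_c$ is finite.
\begin{itemize}
\item[\textbf{(D1)}] $d\geq4$, and $J_x$ is an even function of each coordinate of $x$.
\item[\textbf{(D2)}] There is $c>0$ such that $J_x\geq c|x|^{-3d/2}$ for all $x\neq0$.
\end{itemize}

\begin{Def}
A \emph{mirror} is a hyperplane $\{x_i=k\}$ or $\{x_i\pm x_j=k\}$, with $k\in\Z$ and $i\neq j$. The interaction is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. It is \emph{monotone} if it is symmetric and $J_{x-y}\geq J_{x-\theta y}$ whenever $\theta$ is the reflection in a mirror and $x\neq y$ lie strictly on the same side of that mirror.
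\end{Def}

Any non-increasing function of an $\ell^p$ norm is monotone. Indeed, $x-y$ and $x-\theta y$ have the same component along the mirror, and the second has the larger normal component. This covers uniform spread-out interactions of every range, exponential decay, and all power laws.

For $f$ in the space $\mathcal C_0(\mathbb R^d)$ of continuous compactly supported functions and an integer $L\geq1$, let
\[
T_{f,L,\beta}=\frac1{\sqrt{\Sigma_L(\beta)}}\sum_{x\in\Z^d}f(x/L)\tau_x,\qquad\Sigma_L(\beta)=\sum_{x,y\in\Lambda_L}G_\beta(x-y).
\]
A \emph{scaling limit} is a limit, in the sense of finite-dimensional distributions, of $(T_{f,L_n,\beta_n})_f$ under $\langle\cdot\rangle_{\beta_n}$, where $L_n\to\infty$ and $\beta_n\leq\beta_c$.

\begin{Thm}[Triviality of the scaling limits]\label{thm:main}
Assume \textup{\textbf{(D1)}} or \textup{\textbf{(D2)}}, and one of the following:
\begin{itemize}
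\item[$(i)$] the model is Ising or $\varphi^4$, and $J$ is monotone;
\item[$(ii)$] the model is Ising, and $J$ is symmetric and of finite range.
\end{itemize}
Then, for all $f\in\mathcal C_0(\mathbb R^d)$ and $z\in\mathbb R$,
\begin{equation}\label{eq:gauss}
\lim_{L\to\infty}\ \sup_{0<\beta\leq\beta_c}\Big|\big\langle e^{zT_{f,L,\beta}}\big\rangle_\beta-\exp\Big(\frac{z^2}2\langle T_{f,L,\beta}^2\rangle_\beta\Big)\Big|=0 .
\end{equation}
In particular, every scaling limit is Gaussian.
\end{Thm}

The classical measure of the interaction is the renormalised coupling constant \cite{A82,AG}. It is built from Ursell's function
\[
U_4^\beta(x,y,z,t)=\langle\tau_x\tau_y\tau_z\tau_t\rangle_\beta-G_\beta(x-y)G_\beta(z-t)-G_\beta(x-z)G_\beta(y-t)-G_\beta(x-t)G_\beta(y-z).
\]
For $\beta<\beta_c$, let $\xi(\beta)$ be the least integer $R\geq1$ with $\chi_R(\beta)\geq\chi(\beta)/2$, and set
\[
u_4(\beta)=\sum_{x,y,z}|U_4^\beta(0,x,y,z)|,\qquad g(\beta)=\frac{u_4(\beta)}{\chi(\beta)^2\xi(\beta)^d}.
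\]
Near $\beta_c$, Markov's inequality bounds $\xi(\beta)$ by $2^{1/\sigma}$ times the correlation length of order $\sigma$. The next theorem therefore also holds with any of these lengths in place of $\xi$. For the Ising model it requires no monotonicity and no restriction on the range, and under \textbf{(D2)} no lattice symmetry.

\begin{Thm}[Vanishing of the renormalised coupling]\label{thm:g}
Assume \textup{\textbf{(D1)}} or \textup{\textbf{(D2)}}. For the $\varphi^4$ model, assume also that $J$ is monotone. Then $g(\beta)\to0$ as $\beta\nearrow\beta_c$.
\end{Thm}

Both theorems come from an improved tree diagram bound, valid for every interaction satisfying \textbf{(A)}. Put $f_L(x)=e^{-|x|_1/L}$ and
\[
\mathcal U_L(\beta)=\sum_{x,y,z,t}f_L(x)f_L(y)f_L(z)f_L(t)\,|U_4^\beta(x,y,z,t)|,\qquad\mathcal T_L(\beta)=\sum_{u}(f_L*G_\beta)(u)^4 .
\]
Aizenman's tree diagram bound gives $\mathcal U_L\leq2\lambda\mathcal T_L$, where $\lambda$ depends only on $\rho$.

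\begin{Thm}[Improved tree diagram bound]\label{thm:tree}
Assume that $\beta_c<\infty$, that $G_{\beta_c}(x)\to0$ as $|x|\to\infty$, and that $\sum_xG_{\beta_c}(x)^2=\infty$. For every $\varepsilon>0$ there exist $\beta_\varepsilon<\beta_c$ and $L_\varepsilon$ such that
\[
\mathcal U_L(\beta)\leq\varepsilon\,\mathcal T_L(\beta)\qquad\text{for all }\beta\in[\beta_\varepsilon,\beta_c]\text{ and }L\geq L_\varepsilon .
\]
\end{Thm}

It yields a criterion for triviality that involves only an upper bound on the two-point function.

\begin{Thm}[A general criterion]\label{thm:crit}
Assume that $\beta_c<\infty$ and that $G_{\beta_c}(x)\leq A(1+|x|)^{-d/2}$ for some $A$ and all $x$. Then \eqref{eq:gauss} holds.
\end{Thm}

\begin{Rem}[What is not proved]
For reflection positive interactions in $d=4$, the papers \cite{ADC,P} give a rate of convergence and a uniformity in $\rho$. Here $\rho$ is fixed and no rate is obtained. We also do not treat short-range interactions without mirror symmetries. For these, Theorem~\ref{thm:crit} reduces triviality to an infrared bound.
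\end{Rem}

\paragraph{Organisation of the paper.} Section~\ref{sec:tools} collects the classical inputs. Section~\ref{sec:IR} proves the infrared bounds, except for one inequality that is established with random currents in Section~\ref{sec:rc}. Theorem~\ref{thm:tree} is proved in Section~\ref{sec:tree}, and the three triviality theorems in Section~\ref{sec:triv}.

\paragraph{Notations.} The $\ell^\infty$ and $\ell^1$ norms on $\mathbb R^d$ are $|\cdot|$ and $|\cdot|_1$. For a finite set $A$ we write $\tau(A)=\sum_{x\in A}\tau_x$, and $\Vert X\Vert^2=\langle X^2\rangle$ for a random variable $X$. Constants $c,C$ may depend on $d,J,\rho$ and may change from line to line.

\section{Correlation inequalities and the Griffiths--Simon approximation}\label{sec:tools}

Call a probability measure on $\mathbb R^V$, with $V$ finite, \emph{ferromagnetic} if it has density $\exp(\sum_{\{x,y\}}K_{xy}\tau_x\tau_y)$, with all $K_{xy}\geq0$, with respect to some product measure. The factors of the product are arbitrary, so conditioning on some of the coordinates preserves the class. We use the following known facts.

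\begin{enumerate}
\item \emph{FKG inequality} \cite{FKG}. Under a ferromagnetic measure, increasing square integrable functions have non-negative covariance.

\item \emph{Griffiths' and Lebowitz' inequalities} \cite{Gri,Leb,SG}. Correlation functions of \eqref{eq:model} are non-negative and increase with $\Lambda$ and $\beta$. In particular $\beta\mapsto G_\beta(x)$ is left-continuous, and $G_\beta(x)>0$ by \textbf{(A)}. Moreover $U_4^\beta\leq0$.

\item \emph{Newman's inequality} \cite{New}. If $X$ is a finite linear combination of spins with non-negative coefficients and $z\in\mathbb R$, then
\begin{equation}\label{eq:newman}
0\leq\frac{z^2}2\langle X^2\rangle_\beta-\log\langle e^{zX}\rangle_\beta\leq\frac{z^4}{24}\,\big|\langle X^4\rangle_\beta-3\langle X^2\rangle_\beta^2\big| .
\end{equation}

\item \emph{Sharpness} \cite{ABF}. One has $\chi(\beta)\to\infty$ as $\beta\nearrow\beta_c$, and $\beta_c$ is also the threshold for spontaneous magnetisation.

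\item \emph{A criterion for continuity} \cite{ADS}. For the Ising model, if $\inf_A|A|^{-2}\langle\tau(A)^2\rangle_{\beta_c}=0$, the infimum being over finite non-empty sets, then the spontaneous magnetisation vanishes at $\beta_c$. Consequently $G_{\beta_c}(x)\to0$ as $|x|\to\infty$.

\item \emph{The Griffiths--Simon approximation} \cite{SG}; see also \cite[Proposition~2.2]{P}. For the $\varphi^4$ model there are $\lambda>0$ and, for large $N$, a coupling $d_N>0$ with the following property. Define $c_N>0$ by
\begin{equation}\label{eq:lambda}
N^3c_N^4=1/\lambda .
\end{equation}
Replace each $\tau_x$, $x\in\Lambda$, by $c_N\sum_{i=1}^N\sigma_{(x,i)}$, where the $\sigma_{(x,i)}$ are Ising spins and any two of them at the same site are coupled with strength $d_N$. The result is a ferromagnetic Ising model on $\Lambda\times\{1,\dots,N\}$. As $N\to\infty$, the correlation functions of its variables $\tau_x$ converge to those of $\langle\cdot\rangle_{\Lambda,\beta}$. For the Ising model itself we take $N=c_N=\lambda=1$.
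\end{enumerate}

\section{Infrared bounds from the FKG inequality}\label{sec:IR}

\subsection{The averaged bound}

\begin{Prop}\label{prop:avg}
If $d\geq3$ and $J$ is even in each coordinate, then $\beta_c<\infty$ and $\chi_R(\beta_c)\leq CR^2$ for $R\geq1$. Under either \textup{\textbf{(D1)}} or \textup{\textbf{(D2)}}, $\beta_c<\infty$ and
\begin{equation}\label{eq:avg}
\chi_R(\beta_c)\leq CR^{d/2},\qquad R\geq1 .
\end{equation}
\end{Prop}

In the next two lemmas $\beta<\beta_c$, and $\theta$ is an involution of $\Z^d$ with $J_{\theta x-\theta y}=J_{x-y}$ for all $x,y$. Their conclusions involve finitely many values of the two-point function. It therefore suffices to prove them in large finite $\theta$-invariant sets, and we do so.

The first lemma plays the role of the sliding-scale infrared bound of \cite{ADC}.

\begin{Lem}[Midpoint inequality]\label{lem:mid}
Let $A$ and $S$ be finite sets, and suppose that $\theta$ fixes every point of $S$. Then
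\[
\Vert\tau(A)-\tau(\theta A)\Vert^2\leq2\Vert\tau(A)-\tau(S)\Vert^2 .
\]
\end{Lem}

\begin{proof}
Put $X=\tau(A)-\tau(S)$ and $X'=\tau(\theta A)-\tau(S)$, and condition on $\mathcal F=\sigma(\tau_x:x\in S)$. The conditional measure is $\theta$-invariant, so $\langle X\mid\mathcal F\rangle=\langle X'\mid\mathcal F\rangle$. It is also ferromagnetic, and $X,X'$ are increasing in the remaining spins. By FKG,
\[
\langle XX'\mid\mathcal F\rangle\geq\langle X\mid\mathcal F\rangle^2\geq0 .
\]
Hence $\Vert X-X'\Vert^2\leq\Vert X\Vert^2+\Vert X'\Vert^2=2\Vert X\Vert^2$.
\end{proof}

The second lemma plays the role of Gaussian domination. Its proof reads the Hubbard--Stratonovich transformation as a noisy observation of the spins, as is done in stochastic localisation \cite{Eld}.

\begin{Lem}[Dipole bound]\label{lem:dip}
Let $A_1,\dots,A_n,\theta A_1,\dots,\theta A_n$ be pairwise disjoint finite sets. Put $D_i=A_i\cup\theta A_i$ and $A=\bigcup_iA_i$. Suppose that $\beta J_{x-y}\geq\kappa>0$ whenever $x\neq y$ belong to the same $D_i$. Then
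\[
\Vert\tau(A)-\tau(\theta A)\Vert^2\leq n/\kappa .
\]
\end{Lem}

\begin{proof}
Let $s_i=\tau(D_i)+\zeta_i$, where the $\zeta_i$ are centred Gaussian variables of variance $1/\kappa$, independent of each other and of the spins. Conditioning on $s=(s_i)$ multiplies the density of the spins by a constant times
\[
\exp\Big(-\frac\kappa2\sum_i\big(s_i-\tau(D_i)\big)^2\Big).
\]
This changes the single-site measures and lowers by $\kappa$ the coupling between any two points of the same $D_i$. The conditional measure is therefore ferromagnetic. It is also $\theta$-invariant.

Let $X=\tau(A)$ and $X'=\tau(\theta A)$. Symmetry gives $\langle X-X'\mid s\rangle=0$, and FKG gives $\Cov(X,X'\mid s)\geq0$. Thus
\[
\Vert X-X'\Vert^2=\big\langle\Var(X-X'\mid s)\big\rangle\leq\big\langle\Var(X+X'\mid s)\big\rangle\leq\Big\Vert X+X'-\sum_is_i\Big\Vert^2=\frac n\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:avg}]
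Fix $\beta<\beta_c$. For $R$ a power of $2$, let $Q_R=\{0,\dots,R-1\}^d$ and
\[
a_R=R^{-2d}\Vert\tau(Q_R)\Vert^2,\qquad E_R=\max_{1\leq i\leq d}\Vert\tau(Q_R)-\tau(Q_R+R\mathbf e_i)\Vert^2 .
\]

Suppose first that $J$ is even in each coordinate. Let $P_k=\{k\}\times\{0,\dots,R-1\}^{d-1}$ and $v(k)=\Vert\tau(P_0)-\tau(P_k)\Vert^2$. Apply Lemma~\ref{lem:dip} to the reflection in $\{x_1=1/2\}$, with the points of $P_0$ as the sets $A_i$. This gives $v(1)\leq R^{d-1}/(\beta J_{\mathbf e_1})$. Lemma~\ref{lem:mid}, applied to the reflection in $\{x_1=k\}$ with $A=P_0$ and $S=P_k$, gives $v(2k)\leq2v(k)$. So $v(R)\leq R^d/(\beta J_{\mathbf e_1})$. Now
\[
\tau(Q_R)-\tau(Q_R+R\mathbf e_1)=\sum_{k=0}^{R-1}\big(\tau(P_k)-\tau(P_{k+R})\big),
\]
and the other directions are treated in the same way. The triangle inequality yields $E_R\leq CR^{d+2}/\beta$.

Suppose instead that \textbf{(D2)} holds. The point reflection that exchanges $Q_R$ and $Q_R+R\mathbf e_i$ preserves $J$. Lemma~\ref{lem:dip} with $n=1$ and $\kappa=\beta c(2R)^{-3d/2}$ gives $E_R\leq CR^{3d/2}/\beta$.

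Thus $E_R\leq CR^{d+\alpha}/\beta$, with $\alpha=2$ in the first case and $\alpha=d/2$ in the second. In both cases $\alpha<d$. For $\epsilon\in\{0,1\}^d$ put $Y_\epsilon=R^{-d}\tau(Q_R+R\epsilon)$. Then $a_{2R}=\Vert2^{-d}\sum_\epsilon Y_\epsilon\Vert^2$, so
\[
a_R-a_{2R}=\frac1{2\cdot4^d}\sum_{\epsilon,\epsilon'}\Vert Y_\epsilon-Y_{\epsilon'}\Vert^2\leq\frac{d^2E_R}{2R^{2d}}\leq\frac C\beta R^{\alpha-d}.
\]
Since $a_R\leq\chi(\beta)R^{-d}\to0$, summing over dyadic scales gives $a_R\leq CR^{\alpha-d}/\beta$. As $a_{2R}\geq(4R)^{-d}\chi_R(\beta)$, we obtain $\chi_R(\beta)\leq CR^\alpha/\beta$, first for powers of $2$ and then for all $R\geq1$.

Because $\chi_1(\beta)\geq\int\tau^2\mathrm d\rho$, this forces $\beta_c<\infty$. The bound passes to $\beta_c$ by left-continuity. Under \textbf{(D1)} we have $2\leq d/2$, which gives \eqref{eq:avg}.
\end{proof}

\subsection{The pointwise bound}

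To pass from averages to pointwise values we need a form of the Messager--Miracle-Sol\'e inequality.

\begin{Prop}\label{prop:mms}
Assume that $\beta_c<\infty$ and that $(i)$ or $(ii)$ of Theorem~\ref{thm:main} holds. There is $C$ with the following property. If $\theta$ is the reflection in a mirror $\HH$, and $0$ and $y$ lie in the same closed half-space bounded by $\HH$, then
\[
G_{\beta_c}(\theta y)\leq C\,G_{\beta_c}(y).
\]
\end{Prop}

If $0$ or $y$ lies on $\HH$, then $G_{\beta_c}(\theta y)=G_{\beta_c}(y)$. So we may assume that both points lie strictly on one side. Case $(ii)$ is proved in Section~\ref{sec:fold}. Case $(i)$ holds with $C=1$ and is classical \cite{MMS,Heg}.

\begin{proof}[Proof in case $(i)$]
Work in a finite $\theta$-invariant set. For $x$ on the side of $0$, put $t_x=(\tau_x+\tau_{\theta x})/\sqrt2$ and $q_x=(\tau_x-\tau_{\theta x})/\sqrt2$. Condition on the spins of $\HH$ and on all $t_x$ and $|q_x|$. The signs of the non-zero $q_x$ then form an Ising model in zero field, with couplings $\beta_c(J_{x-x'}-J_{x-\theta x'})|q_x||q_{x'}|\geq0$. Hence $\langle\tau_0\tau_y\rangle-\langle\tau_0\tau_{\theta y}\rangle=\langle q_0q_y\rangle\geq0$.
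\end{proof}

\begin{Coro}\label{cor:point}
Under the assumptions of Theorem~\ref{thm:main}, $G_{\beta_c}(x)\leq C(1+|x|)^{-d/2}$ for all $x$.
\end{Coro}

\begin{proof}
Write $G=G_{\beta_c}$. By symmetry we may assume that the coordinates of $x$ are non-negative and that $x_1=|x|=n$. Since $G(x)\leq G(0)<\infty$, we may also assume $n\geq4d$. Proposition~\ref{prop:mms} gives $G(x)\leq CG(y)$ when $y$ is obtained from $x$ by one of two moves:
\begin{itemize}
\item[(a)] replace $x_i$ by an integer $y_i\in[0,x_i]$ of the same parity, using the mirror $\{z_i=(x_i+y_i)/2\}$;
\item[(b)] replace $(x_1,x_i)$ by $(x_1-t,x_i+t)$, where $t\geq0$ and $x_1-t\geq x_i+t$, using the mirror $\{z_1-z_i=x_1-x_i-t\}$.
\end{itemize}
Use (a) to bring $x_2,\dots,x_d$ into $\{0,1\}$. Then use (b) to give them any prescribed values in $[1,n/(2d)]$; the first coordinate stays at least $n/2$. Finally use (a) to give the first coordinate any value in $[0,n/2]$ of the right parity. In at most $2d$ moves we reach at least $cn^d$ points of $\Lambda_n$. Averaging over them gives $G(x)\leq Cn^{-d}\chi_n(\beta_c)$, and \eqref{eq:avg} concludes the proof.
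\end{proof}

\section{Random current representation}\label{sec:rc}

\subsection{Definitions and connection probabilities}

Consider a ferromagnetic Ising model on a finite connected graph with vertex set $V$ and couplings $K_{ab}$. Write $\gamma(a,b)=\langle\sigma_a\sigma_b\rangle$. A \emph{current} $\n$ assigns a non-negative integer to each edge. Its weight is $w(\n)=\prod_{\{a,b\}}K_{ab}^{\n_{ab}}/\n_{ab}!$, and its set of \emph{sources} $\partial\n$ consists of the vertices $a$ for which $\sum_b\n_{ab}$ is odd.

For a set $\mathcal A$ of currents, let $Z^A[\mathcal A]$ be the total weight of those $\n\in\mathcal A$ with $\partial\n=A$. Let $Z^A$ be the total weight of all currents with these sources. Then $\langle\prod_{a\in A}\sigma_a\rangle=Z^A/Z^\emptyset$.

Under $\PP^{A,B}$, the currents $\n_1,\n_2$ are independent, have sources $A$ and $B$, and are sampled proportionally to $w$. We write $xy$ for $\{x\}\Delta\{y\}$, and $\CC(a)$ for the set of vertices joined to $a$ by edges on which $\n_1+\n_2>0$. Primes refer to a second, independent pair of currents.

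The next facts go back to \cite{A82}. They can be found in \cite[Section~3 and Appendix~A]{ADC} and \cite[Section~4]{P}. The vertices need not be distinct. The first is the starting point of the tree diagram bound:
\begin{equation}\label{eq:R1}
|U_4(x,y,z,t)|\leq2\gamma(x,y)\gamma(z,t)\;\PP^{xy,\emptyset}\otimes\PP^{zt,\emptyset}\big[\CC(x)\cap\CC'(z)\neq\emptyset\big].
\end{equation}
The second is the switching lemma: for every function $F$ of $\n_1+\n_2$,
\begin{equation}\label{eq:R2}
\gamma(x,y)\,\EE^{xy,\emptyset}\big[F\,\one_{a\in\CC(x)}\big]=\gamma(x,a)\gamma(a,y)\,\EE^{xa,ay}[F].
\end{equation}
We recall the proof of two further inequalities from \cite[Appendix~A]{ADC}.

\begin{Lem}\label{lem:conn}
For all $S\subset V$ and all vertices $a,b,c,x,y$,
\begin{gather}
\PP^{xa,ay}[\CC(a)\cap S=\emptyset]\leq\PP^{xa,\emptyset}[\CC(a)\cap S=\emptyset],\label{eq:R3}\\
\gamma(a,x)\,\PP^{xa,\emptyset}[b,c\in\CC(a)]\leq\gamma(b,c)\big(\gamma(a,b)\gamma(c,x)+\gamma(a,c)\gamma(b,x)\big).\label{eq:R4}
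\end{gather}
\end{Lem}

\begin{proof}
Let $\mathcal S$ be the union of the clusters that meet $S$. Put $r_x=\langle\sigma_x\sigma_a\rangle_{V\setminus\mathcal S}/\gamma(x,a)$, with $r_x=0$ if $x$ or $a$ is in $\mathcal S$. Griffiths' inequality gives $r_x\in[0,1]$. Summing over the values of $\mathcal S$,
\[
\PP^{xa,ay}[a\notin\mathcal S]=\EE^{\emptyset,\emptyset}[r_xr_y],\qquad\PP^{xa,\emptyset}[a\notin\mathcal S]=\EE^{\emptyset,\emptyset}[r_x].
\]
This proves \eqref{eq:R3}. Since $1-r_xr_y\leq(1-r_x)+(1-r_y)$, it also shows that
\[
\PP^{xa,ay}[a\in\mathcal S]\leq\PP^{xa,\emptyset}[a\in\mathcal S]+\PP^{ay,\emptyset}[a\in\mathcal S].
\]
By \eqref{eq:R2}, the left side of \eqref{eq:R4} equals $\gamma(x,b)\gamma(b,a)\PP^{xb,ba}[c\in\CC(b)]$. Apply the last inequality with $S=\{c\}$, and evaluate its two terms by \eqref{eq:R2}.
\end{proof}

\subsection{Folded currents: proof of Proposition~\ref{prop:mms} in case $(ii)$}\label{sec:fold}

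Folding a current along a mirror was introduced in \cite{ADTW} to prove Messager--Miracle-Sol\'e inequalities without reflection positivity; see also \cite{DP}. We combine it with a local modification.

Write $\HH=\{\ell=0\}$, where $\pm\ell(x)$ equals $x_i-k$ or $x_i\pm x_j-k$, and $\ell(0),\ell(y)>0$. Choose an integer $\varrho$, depending only on $J$, such that $\ell$ changes by at most $\varrho$ along any edge with positive coupling. Work at $\beta_c$ in a large box centred at a lattice point of $\HH$. Let $W=\{0<\ell\leq\varrho\}$. From each $u\in W$, a straight nearest-neighbour path $\pi_u$ of length at most $\varrho$ leads to $\HH$ inside $W\cup\HH$ and inside the box.

Call an edge \emph{crossing} if its endpoints lie strictly on opposite sides of $\HH$. For a current $\n$, let $\n^+$ be its restriction to the edges contained in $\{\ell\geq0\}$ but not in $\HH$. Define $\n^-$ in the same way with $\{\ell\leq0\}$. The \emph{folded} current is $\m=\n^++\theta\n^-$. Let $\mathcal A$ be the event that $y$ is connected to $\HH$ in $\m$.

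\paragraph{Step 1: switching on $\mathcal A$.} Fix $\m$, and fix $\n$ on the crossing edges and on the edges inside $\HH$. View $\m$ as a multigraph $\mathcal M$. Summing over $\n^+$ with the weight $w$ amounts, up to a constant, to counting the subgraphs $\mathcal N\subset\mathcal M$ with the correct parities, where $\mathcal N$ represents $\n^+$ and $\mathcal M\setminus\mathcal N$ represents $\theta\n^-$.

On $\mathcal A$, choose a path $\mathcal K\subset\mathcal M$ from $y$ to $\HH$, stopped at its first visit to $\HH$. The involution $\mathcal N\mapsto\mathcal N\Delta\mathcal K$ changes the parity of $\n$ at $y$ and at $\theta y$. It changes no other parity, because the parity at a vertex of $\HH$ does not depend on $\mathcal N$. Hence
\begin{equation}\label{eq:fold}
Z^{0\,\theta y}[\mathcal A]=Z^{0y}[\mathcal A]\leq Z^{0y}.
\end{equation}

\paragraph{Step 2: forcing $\mathcal A$.} Let $\n\notin\mathcal A$ have sources $\{0,\theta y\}$, and let $\mathcal C$ be the cluster of $y$ in $\m$. The set $\theta\mathcal C$ contains exactly one source, and no edge with $\n^->0$ leaves it. By parity, it contains an endpoint of a crossing edge. So $\mathcal C$ meets $W$.

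Consider the vertices of $W$ that can be reached from $y$ in $\m$ without using an edge contained in $W\cup\HH$. There is at least one. Let $u(\n)$ be the first of them in a fixed ordering. Define $\n'$ by adding $2$ to $\n$ on each edge of $\pi_{u(\n)}$ where $\n$ vanishes. Then $\n'\in\mathcal A$, its sources are unchanged, and
\[
w(\n')\geq c_0\,w(\n),\qquad c_0=\min\big\{1,(\beta_cJ_{\mathbf e_1})^2/2\big\}^{\varrho}.
\]
Only edges contained in $W\cup\HH$ were modified, so $u(\n)$ can be read off from $\n'$. Each $\n'$ therefore has at most $2^\varrho$ preimages, and $Z^{0\,\theta y}[\mathcal A^c]\leq2^\varrho c_0^{-1}Z^{0\,\theta y}[\mathcal A]$.

With \eqref{eq:fold} this gives $Z^{0\,\theta y}\leq(1+2^\varrho/c_0)Z^{0y}$. Divide by $Z^\emptyset$ and let the box grow. \qed

\section{The improved tree diagram bound}\label{sec:tree}

For a non-zero, finitely supported weight $\omega:\Z^d\to[0,\infty)$, define
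\[
m(\omega)=\sum_v\omega(v)G_\beta(v)^2,\qquad q_0(\omega)=\sum_v\omega(v)^2G_\beta(v)^2,
\]
\[
q(\omega)=\sum_{v,w}\omega(v)\omega(w)\,G_\beta(v-w)^2\big(G_\beta(v)+G_\beta(w)\big)^2 .
\]
The \emph{energy} of $\omega$ is
\[
\mathcal E_\beta(\omega)=\frac{q(\omega)+4q_0(\omega)/\lambda}{m(\omega)^2}.
\]
It will bound the ratio between the second moment of a weighted number of intersections and the square of its first moment.

\begin{Prop}\label{prop:tree}
Let $\beta\leq\beta_c$ with $G_\beta(0)<\infty$. Then $\mathcal U_L(\beta)\leq2\lambda\mathcal T_L(\beta)$. If $\omega_1,\dots,\omega_p$ are weights with disjoint supports contained in $\Lambda_r\setminus\{0\}$, then
\[
\mathcal U_L(\beta)\leq2\lambda\Big[\frac1{p+1}+\max_{1\leq j\leq p}\Big(1-\frac{e^{-6dr/L}}{\mathcal E_\beta(\omega_j)}\Big)\Big]\mathcal T_L(\beta).
\]
\end{Prop}

\begin{Prop}\label{prop:weights}
Under the assumptions of Theorem~\ref{thm:tree}, for all $r_0\geq1$ and $\delta>0$ there is a weight $\omega$ that vanishes on $\Lambda_{r_0}$ and satisfies $\mathcal E_{\beta_c}(\omega)<1+\delta$.
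\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Apply Proposition~\ref{prop:weights} $p$ times, each time with $\Lambda_{r_0}$ containing the previous supports. This gives weights with disjoint supports in some $\Lambda_r\setminus\{0\}$ and with $\mathcal E_{\beta_c}(\omega_j)<1+1/p$. Each energy depends continuously on finitely many values of $G_\beta$. By left-continuity, the same inequalities hold for $\beta$ close to $\beta_c$. For such $\beta$ and for $L\geq6drp$, the bracket in Proposition~\ref{prop:tree} is at most $3/p$. Take $p\geq6\lambda/\varepsilon$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tree}}

Let $h=f_L*G_\beta$. We may assume $\sum_uh(u)^4<\infty$. The only regularity we need comes from the choice of $f_L$:
\begin{equation}\label{eq:lip}
e^{-|v|_1/L}\leq\frac{h(u+v)}{h(u)}\leq e^{|v|_1/L},\qquad u,v\in\Z^d .
\end{equation}

Fix a box $\Lambda$ and consider the Ising model on $V=\Lambda\times\{1,\dots,N\}$ from Section~\ref{sec:tools}. Write $\bar a\in\Lambda$ for the site of $a\in V$. In this model let $G'(u,v)=\langle\tau_u\tau_v\rangle$ and $h'(u)=\sum_{x\in\Lambda}f_L(x)G'(u,x)$. Put also
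\[
\hat f(a)=c_Nf_L(\bar a),\qquad\hat h(a)=\sum_{b\in V}\hat f(b)\gamma(a,b).
\]
The $N$ spins at a site are exchangeable, so
\begin{equation}\label{eq:block}
\hat h(a)=\frac{h'(\bar a)}{Nc_N},\qquad\gamma(a,b)\leq\frac{G'(\bar a,\bar b)}{(Nc_N)^2}\quad(a\neq b),
\end{equation}
with equality in the second relation when $\bar a\neq\bar b$. When $\bar a=\bar b$, the right side is the average of $\gamma$ over all pairs at that site, including the diagonal pairs, for which $\gamma=1$.

\paragraph{Step 1: reduction to two clusters with a common root.} Let $\mathcal U'$ be the analogue of $\mathcal U_L(\beta)$ in this model. By multilinearity it is at most the sum of $\hat f(x)\hat f(y)\hat f(z)\hat f(t)|U_4(x,y,z,t)|$ over $V^4$.

Apply \eqref{eq:R1}, and let $\mathcal I$ denote the intersection of the two clusters. Write $\one_{\mathcal I\neq\emptyset}=\sum_{a\in\mathcal I}1/|\mathcal I|$, and apply \eqref{eq:R2} to each pair of currents. This gives
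\[
\mathcal U'\leq2\sum_{a\in V}\ \sum_{x,y,z,t\in V}\ \Big(\prod_{s=x,y,z,t}\hat f(s)\gamma(s,a)\Big)\ \EE^{xa,ay}\otimes\EE^{za,at}\Big[\frac1{|\mathcal I|}\Big],
\]
where now $\mathcal I=\CC(a)\cap\CC'(a)$.

Let $S_j(a)=\{b\in V:\omega_j(\bar b-\bar a)>0\}$. These sets are disjoint and do not contain $a$. If $\mathcal I$ misses exactly $k$ of them, then $|\mathcal I|\geq1+p-k\geq(p+1)/(k+1)$. Hence
\[
\frac1{|\mathcal I|}\leq\frac1{p+1}\Big(1+\sum_{j=1}^p\one_{\mathcal I\cap S_j(a)=\emptyset}\Big).
\]
Apply \eqref{eq:R3} to the first pair conditionally on the second, and then to the second conditionally on the first. The probability that $\mathcal I$ misses $S_j(a)$ can only increase when the sources $ay$ and $at$ are removed. Define the probability measure
\[
\mathbb P_a=\frac1{\hat h(a)}\sum_{x\in V}\hat f(x)\gamma(x,a)\,\PP^{xa,\emptyset},
\]
and let $\pi_j(\bar a)=\mathbb P_a\otimes\mathbb P_a[\mathcal I\cap S_j(a)=\emptyset]$. By exchangeability this depends only on $\bar a$. Summing over $x,y,z,t$, and using \eqref{eq:block} and \eqref{eq:lambda}, we find
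\begin{equation}\label{eq:step1}
\mathcal U'\leq\frac{2\lambda}{p+1}\sum_{u\in\Lambda}h'(u)^4\Big(1+\sum_{j=1}^p\pi_j(u)\Big).
\end{equation}
This is also valid for $p=0$.

\paragraph{Step 2: the second moment.} Fix $j$ and write $\omega=\omega_j$. Fix $a$ such that $u=\bar a$ satisfies $u+\Lambda_r\subset\Lambda$. By \eqref{eq:R2} and \eqref{eq:R4},
\[
\mathbb P_a[b\in\CC(a)]=\frac{\gamma(a,b)\hat h(b)}{\hat h(a)},\qquad
\mathbb P_a[b,c\in\CC(a)]\leq\gamma(b,c)\,\frac{\gamma(a,b)\hat h(c)+\gamma(a,c)\hat h(b)}{\hat h(a)} .
\]
Consider the weighted number of intersections
\[
\mathcal X=\sum_{b\in\mathcal I}\omega(\bar b-u)
\]
under $\mathbb P_a\otimes\mathbb P_a$. The two clusters are independent, so its moments are obtained by squaring the probabilities above.

Let $\kappa_-$ and $\kappa_+$ be the minimum and maximum of $h'(u+v)/h'(u)$ over $v\in\Lambda_r$. Let $m',q_0',q'$ be defined as $m,q_0,q$, with $G'(u,u+v)$ in place of $G_\beta(v)$ and $G'(u+v,u+w)$ in place of $G_\beta(v-w)$. By \eqref{eq:block} and \eqref{eq:lambda},
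\[
\mathbb E[\mathcal X]\geq\kappa_-^2\lambda m',\qquad\mathbb E[\mathcal X^2]\leq\kappa_+^2\big(\lambda^2q'+4\lambda q_0'\big).
\]
In the second bound, the term $\lambda^2q'$ comes from the pairs $b\neq c$, and the term $4\lambda q_0'$ from the pairs $b=c$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:step2}
\pi_j(u)=1-\mathbb P_a\otimes\mathbb P_a[\mathcal X>0]\leq1-\frac{\kappa_-^4}{\kappa_+^2}\cdot\frac{(m')^2}{q'+4q_0'/\lambda}.
\end{equation}

\paragraph{Step 3: passage to the limit.} Insert \eqref{eq:step2} into \eqref{eq:step1}, using the bound $\pi_j(u)\leq1$ when $u+\Lambda_r\not\subset\Lambda$. The resulting inequality involves only correlation functions of the variables $\tau$, so we may let $N\to\infty$ in the $\varphi^4$ case.

Next let $\Lambda\nearrow\Z^d$. For each $u$, $h'(u)$ increases to $h(u)$. By \eqref{eq:lip}, the right side of \eqref{eq:step2} converges to a limit that is at most $1-e^{-6dr/L}/\mathcal E_\beta(\omega_j)$. Fatou's lemma on the left and dominated convergence on the right prove the second bound of the proposition. The case $p=0$ gives the first. \qed

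\subsection{Proof of Proposition~\ref{prop:weights}}

Write $G=G_{\beta_c}$ and $B(R)=\sum_{v\in\Lambda_R}G(v)^2$. Then $B(R)\to\infty$ and $B(R)\leq CR^d$. Fix $\eta\in(0,1)$ and $M\geq1$, and set $R_0=r_0$ and $C_0=2\cdot4^{d+1}$.

We construct annuli $A_k=\Lambda_{R_k}\setminus\Lambda_{r_k}$, $1\leq k\leq M$, with $R_{k-1}\leq r_k<R_k$. With $b_k=\sum_{v\in A_k}G(v)^2$, they will satisfy:
\begin{itemize}
\item[(a)] $G(w)\leq\eta\,G(v)$ for all $w\in A_k$ and $v\in\Lambda_{R_{k-1}}$;
\item[(b)] $B(R_k+r_k)\leq(1+\eta)b_k$;
\item[(c)] $B(2R_k)\leq C_0b_k$ and $b_k\geq1$.
\end{itemize}
Since $G$ is positive and tends to zero, (a) holds once $r_k$ is large enough. Fix such an $r_k$.

Because $B(R)\leq CR^d$, there are arbitrarily large $n$ with $B(4n)\leq4^{d+1}B(n)$. Take such an $n$, and let $R$ run over the values $n,n+r_k,n+2r_k,\dots$ not exceeding $2n$. If $n\geq r_k$, the product of the ratios $B(R+r_k)/B(R)$ is at most $4^{d+1}$. For $n$ large, one of these ratios is therefore at most $1+\eta/3$. Let $R_k$ be the corresponding value of $R$. For $n$ large we also have $b_k\geq(1-\eta/3)B(R_k)\geq1$. Properties (b) and (c) follow.

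Now let $\omega=\sum_{k=1}^Mb_k^{-1}\one_{A_k}$. Then $m(\omega)=M$ and $q_0(\omega)=\sum_kb_k^{-1}\leq M$. Write $q(\omega)=\sum_{j,k}q_{jk}$, where $q_{jk}=q_{kj}$ collects the terms with $v\in A_j$ and $w\in A_k$.

For the diagonal terms, use $(G(v)+G(w))^2\leq2G(v)^2+2G(w)^2$ and (c):
\[
q_{kk}\leq\frac4{b_k^2}\sum_{v\in A_k}G(v)^2\sum_{w\in A_k}G(v-w)^2\leq\frac{4B(2R_k)}{b_k}\leq4C_0 .
\]
For $j<k$, use (a), the inequality $R_j\leq r_k$, and (b):
\[
q_{jk}\leq\frac{(1+\eta)^2}{b_jb_k}\sum_{v\in A_j}G(v)^2\sum_{w\in A_k}G(v-w)^2\leq(1+\eta)^2\,\frac{B(R_k+r_k)}{b_k}\leq(1+\eta)^3 .
\]
Therefore
\[
\mathcal E_{\beta_c}(\omega)\leq(1+\eta)^3+\frac{4C_0+4/\lambda}M .
\]
This is less than $1+\delta$ when $\eta$ is small and $M$ is large. \qed

\section{Proofs of triviality}\label{sec:triv}

As in \cite[Appendix~C]{P}, the case of a finite bubble diagram $\sum_xG_{\beta_c}(x)^2$ is handled by the ordinary tree diagram bound. When the bubble diagram is infinite we use Theorem~\ref{thm:tree}.

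\subsection{The renormalised coupling constant}

\begin{proof}[Proof of Theorem~\ref{thm:g}]
By \eqref{eq:avg},
\begin{equation}\label{eq:chixi}
\chi(\beta)\leq2\chi_{\xi(\beta)}(\beta_c)\leq C\xi(\beta)^{d/2}.
\end{equation}
In particular $\xi(\beta)\to\infty$ as $\beta\nearrow\beta_c$. Moreover $G_{\beta_c}(x)\to0$. For the Ising model this follows from \eqref{eq:avg} and item 5 of Section~\ref{sec:tools}. For the $\varphi^4$ model it follows from Corollary~\ref{cor:point}.

Fix $\beta<\beta_c$. Young's inequality gives $\mathcal T_L(\beta)\leq\chi(\beta)^4\sum_uf_L(u)^4$. Translation invariance gives
\[
\mathcal U_L(\beta)\geq\sum_uf_L(u)^4\sum_{x,y,z}e^{-(|x|_1+|y|_1+|z|_1)/L}\,|U_4^\beta(0,x,y,z)| .
\]
Letting $L\to\infty$, we see that a bound $\mathcal U_L(\beta)\leq\varepsilon\mathcal T_L(\beta)$ for all large $L$ implies $u_4(\beta)\leq\varepsilon\chi(\beta)^4$, that is,
\[
g(\beta)\leq\varepsilon\,\chi(\beta)^2/\xi(\beta)^d .
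\]

If the bubble diagram is infinite, Theorem~\ref{thm:tree} and \eqref{eq:chixi} give $g(\beta)\to0$. If it is finite, take $\varepsilon=2\lambda$. For every fixed $r$, the Cauchy--Schwarz inequality gives
\[
\chi(\beta)\leq2\chi_r(\beta_c)+C\xi(\beta)^{d/2}\Big(\sum_{|x|>r}G_{\beta_c}(x)^2\Big)^{1/2}.
\]
Hence $\chi(\beta)=o(\xi(\beta)^{d/2})$, and again $g(\beta)\to0$.
\end{proof}

\subsection{The scaling limits}

Theorem~\ref{thm:main} follows from Corollary~\ref{cor:point} and Theorem~\ref{thm:crit}, so it remains to prove the latter.

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $\beta\leq\beta_c$, and write $h=f_L*G_\beta$ and $\Sigma_L=\Sigma_L(\beta)$. Constants may now depend on $A$, but not on $\beta$ or $L$.

\paragraph{Step 1: bounds on the tree diagram.} We have $f_L\leq\sum_{k\in\Z^d}e^{-|k|_1}\one_{(2L+1)k+\Lambda_L}$. By the Cauchy--Schwarz inequality, the magnetisations of any two translates of $\Lambda_L$ have covariance at most $\Sigma_L$. It follows that
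\begin{equation}\label{eq:cover}
\sum_{y\in u+\Lambda_L}h(y)\leq C\Sigma_L\quad(u\in\Z^d),\qquad\sum_{x,y}f_L(x)f_L(y)G_\beta(x-y)\leq C\Sigma_L .
\end{equation}
Together with \eqref{eq:lip}, the first bound gives
\begin{equation}\label{eq:sup}
\sup_uh(u)\leq C\Sigma_L/L^d .
\end{equation}

The hypothesis on $G_{\beta_c}$ gives $h(u)\leq CL^d(L+|u|)^{-d/2}$. To see this, write $h(u)=\sum_xf_L(u-x)G_\beta(x)$ and split the sum at $|x|=(L+|u|)/4$. The outer part is at most $CL^d(L+|u|)^{-d/2}$. The inner part is at most $C(L+|u|)^{d/2}e^{-3|u|/(4L)}$, which obeys the same bound.

Hence $|\{u:h(u)>t\}|\leq CL^{2d}/t^2$ for all $t>0$. With \eqref{eq:sup},
\begin{equation}\label{eq:T1}
\mathcal T_L(\beta)=\int_0^{\sup h}4t^3\,|\{u:h(u)>t\}|\,\mathrm dt\leq CL^{2d}(\sup h)^2\leq C\Sigma_L^2 .
\end{equation}

Suppose next that $G_{\beta_0}\in\ell^2(\Z^d)$ for some $\beta_0\leq\beta_c$. By \eqref{eq:sup},
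\begin{equation}\label{eq:T2}
\sup_{\beta\leq\beta_0}\frac{\mathcal T_L(\beta)}{\Sigma_L(\beta)^2}\leq CL^{-2d}\Vert f_L*G_{\beta_0}\Vert_{\ell^2}^2\underset{L\to\infty}{\longrightarrow}0 .
\end{equation}
The convergence holds because, for every $r$, Young's inequality gives
\[
\Vert f_L*G_{\beta_0}\Vert_{\ell^2}\leq CL^{d/2}\chi_r(\beta_0)+CL^d\Vert G_{\beta_0}\one_{\Lambda_r^c}\Vert_{\ell^2}.
\]

\paragraph{Step 2: the fourth cumulant vanishes.} We claim that
\begin{equation}\label{eq:U0}
\lim_{L\to\infty}\ \sup_{\beta\leq\beta_c}\ \mathcal U_L(\beta)/\Sigma_L(\beta)^2=0 .
\end{equation}
If $G_{\beta_c}\in\ell^2$, this follows from $\mathcal U_L\leq2\lambda\mathcal T_L$ and \eqref{eq:T2} with $\beta_0=\beta_c$.

Otherwise fix $\varepsilon>0$. For $\beta\in[\beta_\varepsilon,\beta_c]$ and $L\geq L_\varepsilon$, Theorem~\ref{thm:tree} and \eqref{eq:T1} bound the ratio by $C\varepsilon$. For $\beta\leq\beta_\varepsilon$ the ratio tends to zero uniformly, by \eqref{eq:T2} with $\beta_0=\beta_\varepsilon$, since $G_{\beta_\varepsilon}$ is summable. This proves \eqref{eq:U0}.

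\paragraph{Step 3: Gaussianity.} Let $f\in\mathcal C_0(\mathbb R^d)$ be non-negative. Then $f(x/L)\leq C_ff_L(x)$ for all $x$ and $L$. By \eqref{eq:cover} the variance of $T_{f,L,\beta}$ is bounded. By \eqref{eq:U0} its fourth cumulant tends to zero uniformly in $\beta$. So \eqref{eq:newman} gives \eqref{eq:gauss} for such $f$.

For general $f=f^+-f^-$, take any $L_n\to\infty$ and $\beta_n\leq\beta_c$. Put $X_n^\pm=T_{f^\pm,L_n,\beta_n}$, and pass to a subsequence along which the covariance matrix of $(X_n^+,X_n^-)$ converges. The entire functions
\[
(z_1,z_2)\mapsto\big\langle\exp(z_1X_n^++z_2X_n^-)\big\rangle_{\beta_n}
\]
are locally uniformly bounded on $\mathbb C^2$, by \eqref{eq:newman} and the Cauchy--Schwarz inequality. On $[0,\infty)^2$ they converge, by the non-negative case, to the Laplace transform of the centred Gaussian vector with the limiting covariance. By Vitali's theorem they converge to it on all of $\mathbb C^2$. Evaluating at $(z,-z)$ shows that the difference in \eqref{eq:gauss} tends to zero along the subsequence. Since $(L_n,\beta_n)$ was arbitrary, \eqref{eq:gauss} follows.

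Finally, $T_{f,L,\beta}$ is linear in $f$ and has bounded variance. So \eqref{eq:gauss} implies that every finite-dimensional marginal of a scaling limit is Gaussian.
\end{proof}

\end{document}
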